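\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Hyper-bitangent curves and Calabi--Yau manifolds]{Hyper-bitangent curves and the exceptional set of Calabi--Yau manifolds}
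\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use rational curves meeting an anticanonical divisor in two points to compute Lang's exceptional set for a large class of Calabi--Yau manifolds. We prove that rational curves are Zariski dense in a very general Calabi--Yau complete intersection of any dimension $n\geq 3$. The same holds for very general anticanonical hypersurfaces in rational homogeneous spaces, and in any manifold whose anticanonical class is a sum of three very ample classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we build rational curves on manifolds with trivial canonical bundle out of curves that meet a divisor in few points. Let $X$ be a smooth complex projective variety. Its \emph{algebraic exceptional set}, $\Exc(X)$, is the Zariski closure of the union of the images of all non-constant rational maps to $X$ from $\PP^1$ or from abelian varieties. We are motivated by the following conjecture of Lang \cite{Lan86}.

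\begin{conjecture}\label{conj}
$\Exc(X)\neq X$ if and only if $X$ is of general type.
\end{conjecture}

Lang also conjectured that $\Exc(X)$ equals the \emph{analytic exceptional set}, the Zariski closure of the union of all entire curves in $X$.

The ``if'' part has a quasi-projective analogue. For the complement of a nodal plane curve $B$ of degree at least $4$, it says that only finitely many rational curves are \emph{hyper-bitangent} to $B$, i.e. have at most two points of their normalization over $B$. Caporaso and Turchet \cite{CT} described these curves when $B$ has three components. Guo, Hou and Xie \cite[Theorem 1.2]{GHX} have now obtained finiteness, and the equality of the two exceptional sets, on all surfaces of log general type. They use the work on Vojta's conjecture announced by OpenAI.

We are concerned with the ``only if'' part, where curves have to be produced. Its essential case is that of simply connected manifolds with trivial canonical bundle. For K3 surfaces it follows from \cite{MM}, and in fact rational curves are Zariski dense; see \cite{Chen} for very general surfaces and \cite{CGL} for all of them. Clemens \cite{Cle} found infinitely many rigid rational curves on a very general quintic threefold, and this was refined and extended to other threefolds in \cite{Katz, Kley}. These constructions start from a K3 surface inside a nodal threefold. The density problem is discussed in Voisin's survey \cite{Voi03}, and we claim no priority for the quintic threefold. Our result holds in every dimension.

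\begin{thm*}
Let $V$ be a smooth projective variety of dimension at least $4$. Assume one of the following.
\begin{enumerate}[(a)]
\item $-K_V$ is a sum of three very ample divisors.
\item $-K_V=L_1+L_2$ with $L_1,L_2$ very ample and $L_2-L_1$ nef, and $V$ is an intersection of quadrics in the embedding given by $|L_2|$.
\end{enumerate}
Then rational curves are Zariski dense in a very general $X\in|-K_V|$. In particular Conjecture~\ref{conj} holds for $X$, and the algebraic and analytic exceptional sets of $X$ coincide.
\end{thm*}

No generality is required of $V$. The theorem covers all families of Calabi--Yau complete intersections of dimension at least $3$ in projective space, and the anticanonical hypersurfaces of all rational homogeneous spaces of dimension at least $4$; see Corollary~\ref{cor-ci}. It follows from Theorem~\ref{main}, which is about degenerations to a union of two Fano manifolds.

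This falls short of Conjecture~\ref{conj} for all Calabi--Yau manifolds. We need a degeneration, and we say nothing about special members of the family.

Here is the idea. We degenerate $X$ to a union $Y_1\cup Y_2$ of two Fano manifolds meeting along an anticanonical divisor $D$. Rational curves hyper-bitangent to $D$ define correspondences on $D$, and composing them gives chains that run alternately through $Y_1$ and $Y_2$. Under a transversality condition, a chain deforms to $X$ when its two ends lie on the singular locus of the total space. The main difficulty is to show that the chains reach infinitely many points. For this we let the correspondences vary continuously, and show that they could not vary if their orbits were finite.

Several ingredients have a history. Voisin \cite{Voi04} observed that such curves give correspondences which rescale the volume form of $D$; Lemma~\ref{lm-vol} is essentially hers. Rational curves with at most two points at infinity are studied in \cite{KM}, and our degeneration of curves with prescribed poles is close in spirit to \cite{KY}. The trace argument in Proposition~\ref{prop-inf} adapts Mumford's method \cite{Mum}. Chains in a union of two surfaces were used by Chen \cite{Chen}, and Proposition~\ref{prop-smooth} is a variant of the smoothing results in \cite{Li,NS}. Our proofs do not depend on \cite{GHX} or on the work it relies on.

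\subsection*{Outline of the paper}
Section~\ref{sec-hyp} constructs the families of curves we need on a single Fano manifold. In Section~\ref{sec-chains} we assemble them into chains, smooth the chains, and prove the Theorem. Section~\ref{sec-ex} contains examples.

\subsection*{Notation and terminology}
The ground field is $\C$, and $n\geq 3$ throughout. The data of each argument are defined over a countable algebraically closed field $k_0\subset\C$. A point of an irreducible $k_0$-variety is \emph{generic} if it lies in no proper closed subset defined over $k_0$. A property holds for a \emph{very general} point if it holds for all generic points, for some $k_0$.

Any two generic points are conjugate under $\Aut(\C/k_0)$. A dominant $k_0$-morphism sends generic points to generic points. If source and target have the same dimension, the preimages of a generic point are generic.

A map $f:\PP^1\to Y$ to a smooth variety is \emph{free} if $f^*T_Y$ is globally generated. A family of curves is \emph{covering} if it is of finite type and its union is Zariski dense. We refer to \cite[Chapters II and V]{Kol} for the deformation theory of rational curves and for the rational connectedness of Fano manifolds.

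\section{Hyper-bitangency to an anticanonical divisor}\label{sec-hyp}

\subsection{Preliminaries on the volume form}
Let $Y$ be a smooth projective $n$-fold and $D\in|-K_Y|$ a smooth connected divisor. Let $\Omega$ be a generator of $H^0(K_Y+D)$. Its residue $\omega$ is a nowhere vanishing $(n-1)$-form on $D$; in particular $D$ is not uniruled. If $D$ is very ample we call $(Y,D)$ a \emph{Fano pair}. The words ``degree'' and ``conic'' then refer to $D$.

A \emph{curve of type} $(m_1,\dots,m_s)$ is a map $f:\PP^1\to Y$, birational onto its image, such that $f^*D=\sum m_iP_i$ for distinct points $P_i$.

\begin{lemma}\label{lm-vol}
Let $M$ be a smooth irreducible variety of dimension $n-1$, and let $F:\PP^1\times M\to Y$ be a morphism with
\[
F^*D=a(0\times M)+b(\infty\times M),\qquad a,b\geq 0.
\]
\begin{enumerate}[(a)]
\item If $ab=0$, then $F$ is not dominant.
\item If $ab\neq0$, let $p,q:M\to D$ be the evaluations at $0$ and $\infty$. Then
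\[
a\,p^*\omega=-b\,q^*\omega ,
\]
and if one of $F,p,q$ is dominant, so are the others.
\item If moreover $p$ is \'etale at $f\in M$, then so is $q$, and $dF$ gives an isomorphism
\[
(\C\, z\partial_z\oplus T_fM)\otimes\cO_{\PP^1}\cong f^*T_Y(-\log D).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The form $F^*\Omega$ has at most simple poles, along $0\times M$ and $\infty\times M$. Hence $F^*\Omega=\frac{dz}{z}\wedge\eta$ for a regular $(n-1)$-form $\eta$ on $M$, and $F$ is dominant exactly when $\eta\neq0$. If $ab=0$, one of the two poles is absent, so $\eta=0$. Otherwise, taking residues gives $\eta=a\,p^*\omega=-b\,q^*\omega$. Finally, the determinant of the map in (c) is the value of $\eta$ at $f$.
\end{proof}

\begin{remark}\label{rk-gen}
Let $(Y,D)$ be a Fano pair. Let $f$ parametrize a rational curve through a generic point of $Y$ or of $D$. The smallest $k_0$-subvariety of $\Hom(\PP^1,Y)$ containing $f$ is then a covering family. Indeed, in the second case the curve does not lie in $D$, so this family sweeps out an irreducible variety properly containing $D$.

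Hence $f$ is free and, by Lemma~\ref{lm-vol}(a), $f^{-1}(D)$ has at least two points. If the curve is a conic, it meets $D$ transversally, and by Lemma~\ref{lm-vol}(b) both intersection points are generic in $D$.
\end{remark}

\subsection{Hyper-bitangent curves with a transverse branch}
We need curves having contact of order exactly one with $D$ at one or two points.

\begin{prop}\label{prop-exist}
Let $(Y,D)$ be a Fano pair.
\begin{enumerate}[(a)]
\item If two distinct conics pass through a generic point of $D$, then $Y$ has covering families of curves of types $(1,1)$ and $(1,1,2)$.
\item Otherwise, for some $r\geq2$, it has covering families of curves of types $(1,r)$ and $(1,1,r-1)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $Q,Q'$ be two conics through a generic $x\in D$. They are free and of type $(1,1)$. Glue them at $x$, and smooth the node by the equation $uv=\epsilon$. The pull-back of $T_Y$ to the nodal curve is globally generated and has no $H^1$. So the map to $Y$ extends to a family with two parameters $(\epsilon,\delta)$, where $\partial_\delta$ moves the image of the node transversally to $D$.

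Near the node, the preimage of $D$ is a smooth surface. It is a double cover of the $(\epsilon,\delta)$-plane with only one point over the origin, so it is branched along a curve through the origin. This curve is not $\epsilon=0$, because for $\epsilon=0\neq\delta$ each of the two branches meets $D$. Hence there are curves of type $(1,1,2)$ arbitrarily close to $Q\cup Q'$. They are birational onto their images since $Q+Q'$ is reduced. As the conics $Q$ are dense in $Y$, so are these curves.

\smallskip
(b) Let $k$ be the smallest integer $\geq3$ which is the degree of a covering family of rational curves. It exists because $Y$ is rationally connected. By Remark~\ref{rk-gen}, a rational curve of degree less than $k$ through a generic point of $Y$ or of $D$ is a conic. We fix a generic $y\in Y$ and look for a curve of type $(1,k-1)$ through it.

Embed $Y$ in $\PP^N$ so that $D$ is cut out by the first coordinate, and write $y=(1:y_1:\dots:y_N)$. A map of degree $k$ sending $0$ to $y$ is a tuple $(g_0,\dots,g_N)$ of polynomials of degree at most $k$ with constant terms $(1,y_1,\dots,y_N)$. Let $H$ be an irreducible component of the space of such maps to $Y$ whose general member is birational onto its image. By freeness $\dim H=k$.

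The closure $\overline H$ in the affine space of non-constant coefficients is stable under $z\mapsto\lambda z$, which acts with positive weights. The map $g_0:\overline H\to\A^k$ is equivariant. Its fiber over $g_0=1$ consists of morphisms $\A^1\to Y\setminus D$ through $y$, which are constant by Remark~\ref{rk-gen}. Hence $g_0$ is finite, and therefore surjective. Thus a general effective divisor of degree $k$ on $\PP^1$ is the pull-back of $D$ by a birational member of $H$.

Choose general $b,c_2,\dots,c_k\in\C$. After a base change we obtain a family of birational maps $f_\epsilon\in H$ with
\[
f_\epsilon^*D=P_1+\dots+P_k,\qquad P_1=b,\quad P_j=1+\epsilon c_j\quad(j\geq2).
\]
Let $f:C\to Y$ be its limit as $\epsilon\to0$, as a stable map marked by $o=0$ and by the $P_j$. The tree $C$ has a component $C_1$, with coordinate $(z-1)/\epsilon$, from which $P_1,\dots,P_k$ are seen in $k$ different directions. The point $o$ is seen in the same direction as $P_1$.

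\begin{claim}
Every connected component of $f^{-1}(D)$ contains one of the $P_j$.
\end{claim}

Otherwise it is the support of a connected component $W$ of the pull-back of $D$ to the total space of the family. As $f(o)\notin D$, the divisor $W$ is supported on a proper part of the fiber. Then $D\cdot f_*W=W^2<0$, which is absurd. The claim is proved.

Since $f(o)\neq f(P_1)$, there is a first non-contracted component $R$ on the path from $o$ to $P_1$. Its image contains $y$, so $R$ has at least two points over $D$. They lie in different connected components of $f^{-1}(D)$, because $C$ is a tree. One of these components contains some $P_j$ with $j\geq2$, and hence contains $C_1$. Thus $f(C_1)\subset D$.

It follows that every connected component $O$ of $C\setminus f^{-1}(D)$ has at most two punctures. Indeed, by the claim three punctures would lead to three of the $P_j$, seen in three different directions from a component of $C$ meeting $O$. The only component with this property is $C_1$, which does not meet $O$.

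Suppose that $f(R)$ has degree less than $k$, so that it is a conic $Q$. Let $R'$ be a component mapping onto $Q$. Let $R''$ be a non-contracted component joined to $R'$ directly or through contracted components. The junction lies over $D$, for otherwise we would find three punctures. So $f(R'')$ is a rational curve of degree less than $k$ through a point of $Q\cap D$. This point is generic in $D$, hence $f(R'')=Q$ by hypothesis. By induction $f(C)=Q$.

But $Q$ has trivial normal bundle, so it has a neighborhood fibered in conics over a polydisc. Then $f_\epsilon$ maps into a conic for small $\epsilon$, a contradiction.

Therefore $f(R)$ has degree $k$, and all the other components are contracted. The points $P_2,\dots,P_k$ specialize to one point of $R$, and $P_1$ to another. So $f|_R$ has type $(1,r)$ with $r=k-1$. As $y$ is generic, these curves form a covering family.

Finally, let $f$ be a general member of this family. By Lemma~\ref{lm-vol}(c), $H^1(f^*T_Y(-\log D))=0$. Hence $H^0(f^*T_Y)\to H^0(f^*\cO_D(D))$ is surjective, and the morphism $f\mapsto f^*D$ to $|\cO_{\PP^1}(k)|$ is smooth at $f$. So there are curves of type $(1,1,r-1)$ arbitrarily close to $f$.
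\end{proof}

\subsection{Moving a third point}
Curves with three points on $D$ have one more parameter than hyper-bitangent ones. The next lemma shows that, when one of the points is fixed, this parameter moves the other two.

\begin{lemma}\label{lm-three}
Let $(Y,D)$ be a Fano pair with a covering family of curves of type $(1,1,r)$. Then there is a smooth irreducible $n$-dimensional family $N$ of maps $f:\PP^1\to Y$ with
\[
f^*D=(0)+(1)+r(\infty)
\]
having the following property. The evaluations $p,c,q:N\to D$ at $0,1,\infty$ are smooth, and at every point the lines $\ker dp$, $\ker dc$, $\ker dq$ are distinct.
\end{lemma}

\begin{proof}
Take a covering component $N$ of the scheme of birational maps with the given $f^*D$, and a general $f\in N$. Put $E=f^*T_Y(-\log D)$, a bundle of degree $0$. We have $\dim N\geq\chi(E)=n$, and the Zariski tangent space of the scheme at $f$ is $H^0(E)$. The logarithmic differential of $f$ gives an exact sequence
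\[
0\to\cO_{\PP^1}(-1)\to E\to\cN\to0 ,
\]
so $H^i(E)=H^i(\cN)$ for all $i$. Near each of $0,1,\infty$ the sheaf $\cN$ is locally free, and its fiber there is the tangent space of $D$. The maps $dp,dc,dq$ are the evaluations of sections of $\cN$ at these points.

Since the family is covering, $\cN$ is generically generated by global sections. So $H^1(\cN)=0$, and $N$ is smooth of dimension $n$ at $f$.

Suppose $\cN$ has torsion for general $f$. Integrating torsion sections, we get a non-constant family in $N$ with constant image. Its members are birational, so they differ by automorphisms of $\PP^1$ preserving $\{0,1,\infty\}$, which is impossible. Hence $\cN$ is a globally generated bundle of degree $1$, i.e. $\cN\cong\cO(1)\oplus\cO^{\oplus n-2}$. The lemma follows after shrinking $N$.
\end{proof}

\section{Chains of hyper-bitangent curves}\label{sec-chains}

\subsection{Definition and infinite orbits}\label{ss-blocks}
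In this section we fix two Fano pairs $(Y_1,D)$ and $(Y_2,D)$ with the same divisor $D$, and two very ample linear systems $\Lambda_1,\Lambda_2$ on $D$. We assume:
\begin{enumerate}
\item[(T)] in the embedding given by $\Lambda_2$, every line through three distinct points of $D$ is contained in $D$.
\end{enumerate}

By Proposition~\ref{prop-exist} we may assume that $Y_1$ has a covering family of type $(1,1,r_1)$ and $Y_2$ has one of type $(1,r_2)$, with
\begin{equation}\label{eq-r}
r_1r_2\geq2 .
\end{equation}
Indeed, if one of the pairs is in case (a), we call it $Y_1$. Otherwise $r_2\geq2$.

Let $N$ be the family given by Lemma~\ref{lm-three} for $Y_1$. For a smooth $Z\in\Lambda_1$, let $M_1=M_1(Z)$ be the set of $f\in N$ such that
\[
c(f)\in Z,\qquad p(f),q(f)\notin Z,\qquad dc(\ker dp)\not\subset T_{c(f)}Z .
\]
It is smooth of dimension $n-1$, and $p$ is \'etale on it. The pairs $(f,Z)$ with $f\in M_1(Z)$ form a dense open subset of the irreducible incidence variety $\{c(f)\in Z\}\subset N\times\Lambda_1$.

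Let $\widetilde Y_1$ be the blow-up of $Y_1$ along $Z$. The strict transform of $D$ is anticanonical and isomorphic to $D$. The curves in $M_1$ lift to $\widetilde Y_1$, where they no longer meet $D$ at $z=1$. So they become hyper-bitangent of type $(1,r_1)$, and Lemma~\ref{lm-vol} applies to them.

Next fix a smooth $(n-1)$-dimensional family of maps $f:\PP^1\to Y_2$ with $f^*D=(0)+r_2(\infty)$, on which $p$ and $q$ are \'etale. Let $M_2=M_2(Z)$ be its open subset where $p(f),q(f)\notin Z$.

\begin{defi}
A \emph{block} is a tuple $(f_1,f_2,f_3,f_4)\in M_1\times M_2\times M_1\times M_2$ such that
\[
q(f_1)=p(f_2),\qquad q(f_2)=q(f_3),\qquad p(f_3)=q(f_4).
\]
It \emph{starts} at $p(f_1)$ and \emph{ends} at $p(f_4)$.

A \emph{chain} is a finite sequence of blocks, each starting where the previous one ends. Its \emph{joints} are the points of $D$ at which consecutive curves are attached. Its \emph{side points} are the points $c(f)\in Z$ of its curves in $Y_1$.
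\end{defi}

The chains of a given length form a smooth variety. The two ends and all the joints are \'etale maps from this variety to $D$. By Lemma~\ref{lm-vol}(b), the start, the three joints and the end of a block pull $\omega$ back to forms in the ratio
\begin{equation}\label{eq-ratio}
1\ :\ -\frac1{r_1}\ :\ \frac1{r_1r_2}\ :\ -\frac1{r_2}\ :\ 1 .
\end{equation}

\begin{prop}\label{prop-inf}
If $(x,Z)\in D\times\Lambda_1$ is generic, the chains starting at $x$ end at infinitely many different points.
\end{prop}

\begin{proof}
Let $\cW$ be the variety of pairs consisting of $Z$ and a block for $Z$. Let $a,a':\cW\to D$ be the start and the end. Both $(a,Z)$ and $(a',Z)$ are \'etale maps to $D\times\Lambda_1$.

\begin{claim}
$a^*\omega\neq a'^*\omega$ as forms on $\cW$.
\end{claim}

Choose $f_1\in M_1$ with $p(f_1)=x$, and $f_2\in M_2$ with $p(f_2)=q(f_1)$. Set $x'=q(f_2)$. These choices are possible, and $(x',Z)$ is generic, because all the maps involved are \'etale over $D\times\Lambda_1$.

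By Lemma~\ref{lm-three}, the fiber $q^{-1}(x')\subset N$ is a curve on which $c$ is an immersion. Its image contains generic points of $D$, so it is not contained in a line. Hence it meets $Z$ in at least two points. The corresponding pairs $(f,Z)$ are generic in the incidence variety, so these curves $f$ belong to $M_1$. We can therefore choose $f_3\in M_1$ with $q(f_3)=x'$ and $c(f_3)\neq c(f_1)$. Complete the block with some $f_4$.

Now keep $x$ fixed, and move $Z$ in a pencil having $c(f_1)$, but not $c(f_3)$, as a base point. The curves $f_1$ and $f_2$ stay fixed, while $f_3$ moves to first order inside $q^{-1}(x')$. Since $\ker dq\neq\ker dp$, the point $p(f_3)$ moves to first order, and so does the end of the block. We have found a tangent vector to $\cW$ killed by $da$ and not by $da'$. As $a'$ is a submersion, this proves the claim.

Let $O(x,Z)$ consist of $x$ and of the ends of all chains starting at $x$. Suppose it is finite, of cardinality $\nu$. Then it has cardinality $\nu$ for all generic pairs, as they are conjugate. If $y\in O(x,Z)$, then $(y,Z)$ is generic and $O(y,Z)\subset O(x,Z)$. Therefore
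\begin{equation}\label{eq-orbit}
O(y,Z)=O(x,Z).
\end{equation}

The points $y_1,\dots,y_\nu$ of $O(x,Z)$ are the branches of an algebraic multivalued map from $D\times\Lambda_1$ to $D$. The form $\theta=\sum y_i^*\omega$ is a trace of holomorphic forms under generically finite maps of smooth projective varieties. Hence it is holomorphic on $D\times\Lambda_1$; see \cite{Mum,Gri}. As $\Lambda_1$ is a projective space, $\theta$ is the pull-back of a multiple of $\omega$. Restricting to $D\times\{Z\}$ and using \eqref{eq-ratio}, we see that this multiple is $\nu\omega$.

By \eqref{eq-orbit}, the pull-backs of $\theta$ to $\cW$ by $(a,Z)$ and by $(a',Z)$ are equal. So $\nu\,a^*\omega=\nu\,a'^*\omega$, contradicting the claim.
\end{proof}

\subsection{Capping the ends}
From now on we fix a generic $Z_1\in\Lambda_1$, use it to define chains, and enlarge $k_0$ so that $Z_1$ is defined over it. The two ends of a chain are again denoted by $a$ and $a'$.

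\begin{defi}\label{def-cap}
A chain $\gamma$ is \emph{capped} by a smooth divisor $Z\in\Lambda_2$ if
\begin{enumerate}[(i)]
\item $Z$ contains the two ends of $\gamma$, and none of its joints or side points;
\item $a^{-1}(Z)$ and $a'^{-1}(Z)$ meet transversally at $\gamma$ in the variety of chains.
\end{enumerate}
\end{defi}

In this subsection $D$ is embedded by $\Lambda_2$, whose members we regard as hyperplanes. A line through a generic point of $D$ does not lie in $D$. By (T), it contains at most one other point of $D$.

\begin{lemma}\label{lm-cap}
Let $\gamma$ be a chain starting at a generic point of $D$. Assume that this point and the ends of the successive blocks are all distinct. Then $\gamma$ is capped by a general $Z\in\Lambda_2$ through its two ends.
\end{lemma}

\begin{proof}
The chain $\gamma$ is a generic point of a component $P$ of the variety of chains. So if a joint of $\gamma$ coincides with one of its ends, it does so identically on $P$. For the joints inside a block this is excluded by \eqref{eq-r} and \eqref{eq-ratio}. For the other joints it is excluded by hypothesis. The side points lie on $Z_1$, and the ends do not. Hence the line through the two ends contains no joint and no side point, which gives (i).

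Shrink $P$ so that $a\neq a'$ everywhere and each line $\overline{aa'}$ comes from only finitely many chains. Let
\[
I=\{(\gamma',Z)\in P\times\Lambda_2:\ a(\gamma'),a'(\gamma')\in Z\}.
\]
This is a smooth irreducible variety of dimension $\dim\Lambda_2+n-3$. It suffices to show that $I$ dominates $\Lambda_2$. For then a general $(\gamma',Z)\in I$ has $Z$ smooth, and satisfies (ii) by generic smoothness.

Suppose the closure $\Sigma$ of the image is not $\Lambda_2$. It contains infinitely many linear spaces of codimension $2$, dual to the lines $\overline{aa'}$, so it is a hypersurface. As $n\geq3$, infinitely many of these spaces pass through a general point of $\Sigma$. They all lie in the tangent hyperplane at that point, so $\Sigma$ equals this hyperplane. In other words, all the lines $\overline{aa'}$ pass through one point $v$.

By (T), we have $v\notin D$, and the projection from $v$ is finite of degree $2$ on $D$. Its covering involution $\iota$ is regular, since $D$ is normal, and $a'=\iota\circ a$. It acts on $\cO_D(1)$, fixing the linear forms that vanish at $v$. If $h$ is a linear form with $h(v)\neq0$, then $h-\iota^*h$ is a non-zero section of $\cO_D(1)$, and $\iota$ fixes its zero divisor pointwise. Hence $\iota^*\omega=-\omega$. This contradicts \eqref{eq-ratio}.
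\end{proof}

\begin{prop}\label{prop-dense}
If $Z_2\in\Lambda_2$ is generic, the joints of the chains capped by $Z_2$ are Zariski dense in $D$.
\end{prop}

\begin{proof}
Let $J\subset D\times\Lambda_2$ be the set of pairs $(x,Z)$ such that $x$ is a joint of a chain capped by $Z$. It is a countable union of images of irreducible $k_0$-varieties, each of which dominates $\Lambda_2$ by Definition~\ref{def-cap}(ii).

Suppose the fiber of $J$ over $Z_2$ is not dense. Its closure is defined over $k_0(Z_2)$, so it spreads out to a proper closed $k_0$-subset of $D\times\Lambda_2$ containing $J$. Hence there is an integer $d$ such that, for every generic $x\in D$, the fiber $J_x$ lies in a hypersurface $\Sigma_x\subset\Lambda_2$ of degree at most $d$.

Fix $m>d$. Only finitely many blocks start at any given point. So, by Proposition~\ref{prop-inf}, there is a shortest chain from a generic point to some other point that has exactly $2m$ blocks. Let
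\[
x_{-m},\dots,x_0,\dots,x_m
\]
be its start and the ends of its blocks. These points are generic and distinct.

For $1\leq i,j\leq m$, apply Lemma~\ref{lm-cap} to the subchain from $x_{-i}$ to $x_j$, which has $x_0$ as a joint. It shows that $\Sigma_{x_0}$ contains the linear space
\[
\Pi_{i,j}=\{Z\in\Lambda_2:\ x_{-i},x_j\in Z\}.
\]
For fixed $i$ these are $m$ hyperplanes of $\Pi_i=\{Z: x_{-i}\in Z\}$, and they are distinct by (T). Since $m>d$, we get $\Pi_i\subset\Sigma_{x_0}$. So $\Sigma_{x_0}$ contains the $m$ distinct hyperplanes $\Pi_1,\dots,\Pi_m$, which is impossible.
\end{proof}

\subsection{Smoothing capped chains}
The divisors $Z_1$ and $Z_2$ will be the singular locus of the total space of our degeneration.

\begin{defi}\label{def-deg}
A \emph{smoothing of $Y_1\cup Y_2$ pinched along $Z_1+Z_2$} is a flat projective morphism $\cX\to T$ to a smooth curve, with a point $0\in T$ and a local parameter $t$ at $0$, satisfying the following conditions.
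\begin{enumerate}[(i)]
\item The geometric generic fiber is integral. The fiber $\cX_0$ is the union of $Y_1$ and $Y_2$ along $D$, and the morphism is smooth along $\cX_0\setminus D$.
\item At a point of $D\setminus(Z_1\cup Z_2)$, the family is analytically isomorphic over $T$ to $\{xy=t\}\subset\C^{n+1}\times T$.
\item At a point lying on exactly one $Z_i$, it is likewise isomorphic to $\{xy=tg\}$, with $Z_i$ cut out on $D$ by $g$.
\end{enumerate}
Here $x,y,g$ are among the coordinates of $\C^{n+1}$.
\end{defi}

\begin{prop}\label{prop-smooth}
Let $\cX\to T$ be as above, and let $\gamma$ be a chain capped by $Z_2$. Put $e=r_1r_2$ and $t=\tau^e$. Then there is a flat projective curve $\cC$ over $\C[[\tau]]$, with generic fiber $\PP^1$, and a $T$-morphism $\cC\to\cX$ which maps the special fiber onto the union of the curves of $\gamma$.
\end{prop}

\begin{proof}
In each block, precompose $f_2$ with $z\mapsto z^{r_1}$ and $f_3$ with $z\mapsto z^{r_2}$. Gluing the domains at the joints, we get a map $f:C\to\cX_0$ from a chain of copies of $\PP^1$, which go alternately to $Y_1$ and $Y_2$.

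At each node the two branches have the same order of contact $m$ with $D$. It equals $r_1$, $r_1r_2$, $r_2$ inside a block, and $1$ between two blocks, so it divides $e$. We call the other points of $f^{-1}(D)$ \emph{crossings}. At a crossing, $f$ meets $D$ transversally at a point lying on exactly one $Z_i$.

\smallskip\noindent
\emph{Local forms.} At a node, let $u,v$ be the coordinates of the form $z^{\pm1}$ on the two components that vanish there. In the chart $xy=t$ we have $x=u^m\alpha(u)$ on one branch and $y=v^m\beta(v)$ on the other, with $\alpha,\beta$ units. Choose $\lambda$ with $\lambda^m\alpha(0)\beta(0)=1$. Then there is a unit $\phi$ on $C$ near the node such that
\begin{equation}\label{eq-node}
x=u^m\phi,\qquad y=\lambda^{-m}v^m\phi^{-1}.
\end{equation}
Let $\cC$ be the smoothing of $C$ having charts $uv=\lambda\tau^{e/m}$ at the nodes, glued by inverting the coordinate on each component. It is the base change of a toric surface projective over $\A^1$, and its generic fiber is $\PP^1$. For any unit $\phi$ on $\cC$, the formulas \eqref{eq-node} give $xy=t$.

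At a crossing use the chart $xy=tg$, naming the coordinates so that $f$ lies in $y=0$. The equations
\begin{equation}\label{eq-cross}
y=tw,\qquad g=xw
\end{equation}
define a map to $\cX$ from a space which is smooth over $T$, with relative coordinates $x$, $w$ and the remaining coordinates $z_i$. This map is an isomorphism where $x\neq0$. Over $t=0$ it is a chart of the blow-up of the component $\{y=0\}$ along $\{x=g=0\}$. Since $x\circ f$ has a simple zero, $f$ factors through it.

\smallskip\noindent
\emph{The obstruction space.} Define a vector bundle $\cE$ on $C$ as follows. Away from $f^{-1}(D)$ it is $f^*T_{\cX_0}$. At a node it has basis $x\partial_x-y\partial_y$ and the $\partial_{z_i}$. At a crossing it has basis $\partial_x,\partial_w,\partial_{z_i}$ in the chart \eqref{eq-cross}.

\begin{claim}
$H^1(C,\cE)=0$.
\end{claim}

Let $\cE'$ be defined in the same way, except that at the two ends of the chain we use $f^*T_{Y_i}(-\log D)$. On each component, $\cE'$ is the pull-back of the logarithmic tangent bundle of $(\widetilde Y_1,D)$ or of $(Y_2,D)$. By Lemma~\ref{lm-vol}(c) it is trivial on each component, hence on $C$. By the same lemma, its global sections map onto the tangent space at $\gamma$ of the variety of chains, compatibly with evaluation in $T_D$ at the two ends.

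Let $\cE''\subset\cE'$ be the sheaf of sections whose values in $T_D$ at the two ends are tangent to $Z_2$. By Definition~\ref{def-cap}(ii), the map $H^0(\cE')\to\cE'/\cE''\cong\C^2$ is surjective. Hence $H^1(\cE'')=0$. Near an end, $\cE''$ has basis $x\partial_x,x\partial_g,\partial_{z_i}$ in the coordinates $(x,g,z_i)$, and these fields are regular in the chart \eqref{eq-cross}. So $\cE''\subset\cE$ with a quotient of finite length, and the claim follows.

\smallskip\noindent
\emph{Lifting.} Let $\cC_k\subset\cC$ be defined by $\tau^k=0$. Suppose $f$ has been extended to a $T$-morphism $\cC_k\to\cX$ which has the form \eqref{eq-node} at the nodes and factors through \eqref{eq-cross} at the crossings. We have seen that this holds for $k=1$.

Cover $C$ by small analytic open sets, so that each point of $f^{-1}(D)$ lies in only one of them. On each of these sets the morphism extends to $\cC_{k+1}$ in the same form. At a node we lift $\phi$ and the $z_i$, and elsewhere we use smoothness over $T$.

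The differences of these extensions form a \v{C}ech cocycle with values in $\cE$. A local extension can be changed by $\tau^k$ times any local section of $\cE$ without losing its form. At a node, the section $h(x\partial_x-y\partial_y)$ acts by replacing $\phi$ with $(1+\tau^kh)\phi$. By the claim we can therefore make the extensions agree.

We obtain compatible morphisms $\cC_k\to\cX$ for all $k$. They are algebraic by GAGA. Since $\cC$ is proper, they come from a morphism $\cC\to\cX$ by \cite[Th\'eor\`eme 5.4.1]{EGA}.
\end{proof}

\subsection{Density of rational curves}
We can now prove our main result.

\begin{thm}\label{main}
Let $(Y_1,D)$ and $(Y_2,D)$ be Fano pairs of dimension $n\geq3$. Let $\Lambda_1,\Lambda_2$ be very ample linear systems on $D$ satisfying \textup{(T)}, and let $(Z_1,Z_2)\in\Lambda_1\times\Lambda_2$ be very general. Then rational curves are Zariski dense in the geometric generic fiber of every smoothing of $Y_1\cup Y_2$ pinched along $Z_1+Z_2$.
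\end{thm}

\begin{proof}
Suppose not. The rational curves of each degree form a family of finite type. So there is a proper closed subset of the generic fiber which contains all its rational curves, over all field extensions. Its closure $S\subset\cX$ is flat over $T$, so $\dim S_0\leq n-1$.

By Proposition~\ref{prop-smooth}, $S_0$ contains the curves of every chain capped by $Z_2$. None of these curves lies in $D$. Hence they lie in the irreducible components of $S_0$ other than $D$, and these components meet $D$ in a proper closed subset. This subset contains all the joints, contradicting Proposition~\ref{prop-dense}.
\end{proof}

\begin{proof}[Proof of the Theorem in the introduction]
Write $-K_V=L_1+L_2$. In case (a), take $L_1$ to be one of the three summands and $L_2$ the sum of the other two. Let $Y_i=\{s_i=0\}\in|L_i|$ be general, and put $D=Y_1\cap Y_2$. By Bertini's theorem and adjunction, $(Y_1,D)$ and $(Y_2,D)$ are Fano pairs. Let $\Lambda_i$ be the system cut on $D$ by $|L_i|$.

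We check (T). In case (a), given three distinct points, a product of two sections can be chosen to vanish at two of them and not at the third. So no three points are collinear. In case (b), a line $\ell$ through three points of $D$ lies in every quadric containing $V$, hence in $V$. Then $L_1\cdot\ell\leq L_2\cdot\ell=1$, so $\ell$ lies in both $Y_1$ and $Y_2$.

Choose a generic triple of sections $G_1,G_2,G_3$ of $L_1$, $L_2$, $-K_V$, and set
\[
\cX=\{s_1s_2=tG\}\subset V\times\A^1,\qquad G=G_1G_2+tG_3 .
\]
Let $Z_i$ be the divisor of $G_i$ on $D$. At a point of $D\setminus(Z_1\cup Z_2)$ the section $G$ is a unit. At a point lying on exactly one $Z_i$, the sections $s_1,s_2,G$ are part of a system of coordinates relative to $\A^1$. So, over a neighborhood of $0$, the family $\cX$ is a smoothing pinched along $Z_1+Z_2$, and Theorem~\ref{main} applies.

Because of the term $t^2G_3$, the generic point of $\A^1$ maps to the generic point of $|-K_V|$ over $k_0$. Density of rational curves is unchanged by extensions of algebraically closed fields. Hence it holds for every generic member of $|-K_V|$. The remaining assertions follow because both exceptional sets contain all rational curves.
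\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Complete intersections and homogeneous spaces}
On a rational homogeneous space every ample line bundle is very ample, and embeds the space as an intersection of quadrics \cite[Chapter 3]{BK}.

\begin{cor}\label{cor-ci}
Rational curves are Zariski dense in a very general member of each of the following families of Calabi--Yau manifolds of dimension at least $3$.
\begin{enumerate}[(a)]
\item Complete intersections in projective space.
\item Complete intersections of ample divisors in a rational homogeneous space of Picard number one, other than linear sections.
\item Anticanonical hypersurfaces in any rational homogeneous space.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is a special case of (b). In (b), let $d_1\leq\dots\leq d_c$ be the degrees with respect to the ample generator $H$. Let $V$ be a general complete intersection of degrees $d_1,\dots,d_{c-1}$. Then $-K_V=d_cH$, and by the Koszul complex and Kodaira vanishing every anticanonical section comes from the ambient space. If $d_c\geq3$, case (a) of the Theorem applies. If $d_c=2$, then $V$ is an intersection of quadrics and case (b) applies.

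For (c), write $-K_V=\sum c_iH_i$ in terms of the generators of the nef cone. The Schubert lines form the dual basis and are free, so $c_i\geq2$. Case (b) of the Theorem applies with $L_1=\sum H_i$.
\end{proof}

\subsection{Explicit chains on hypersurfaces}
Let $X\subset\PP^{n+1}$ have degree $n+2$. Take for $Y_1$ a hyperplane and for $Y_2$ a general hypersurface of degree $n+1$. The lines of $Y_1\cong\PP^n$ give a covering family of type $(1,1,n-1)$, and the conics of $Y_2$ give one of type $(1,1)$; see \cite[V.4]{Kol}. Thus \eqref{eq-r} holds with $r_1=n-1$ and $r_2=1$.

The map associated with a block consists of a line, a conic covered $n-1$ times, another line and another conic. Its degree in $\PP^{n+1}$ is $2n+2$. Hence, on a very general $X$, the images of the maps $\PP^1\to X$ of degree a positive multiple of $2n+2$ are already Zariski dense.

\subsection{Double covers}
Let $Y$ be a smooth projective $n$-fold with $-K_Y=L'+L''$, where $L'$ and $L''$ are very ample. Let $D=\{s=0\}$ be a smooth anticanonical divisor. In the total space of $-K_Y$, with tautological section $w$, consider
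\[
(w-s)(w+s)=t(G_1G_2+tG_3),
\]
where $G_1,G_2,G_3$ are generic sections of $L'$, $L'+2L''$ and $-2K_Y$. This is a pinched smoothing of two copies of $Y$ glued along $D$, and (T) holds as in case (a) of the Theorem. By Theorem~\ref{main}, rational curves are Zariski dense in the double cover of $Y$ branched along a very general member of $|-2K_Y|$.

\end{document}
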